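\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\title{On surfaces with prescribed codes\\ of rational double points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all codes of projective surfaces with rational double points: the only obstructions are the discriminant form and certain triple products. In particular, every self-orthogonal ternary code is the code of three-divisible sets of cusps on a simply connected surface of general type.
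\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{2020 {\it Mathematics Subject Classification.} 14J17, 14J29, 14E20.\\
{\it Key words.} rational double point, three-divisible set, code, abelian cover.}}

\section{Introduction}

The purpose of this paper is to find all divisibility relations that can hold among the curves resolving the rational double points of a projective surface.

Let $Y$ be a projective surface whose singularities are rational double points, and let $\widetilde Y$ be its minimal resolution. The exceptional $(-2)$-curves span a root lattice $R$. Assume for the moment that $\widetilde Y$ is simply connected, and let $\overline R$ be the primitive closure of $R$ in $H^2(\widetilde Y,\ZZ)$. The {\em code} of $Y$ is the subgroup
$$\overline R/R\subset R^*/R .$$
For nodes, its words are the even sets (\cite{bea}). For cusps (singularities $A_2$), they come from the three-divisible sets, that is, the sets for which a class $\sum(E_i'+2E_i'')$ is divisible by three (\cite{bar}, \cite{tan}). For general singularities the code need not be a vector space. Such codes were recently studied by Catanese \cite{cat}.

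Codes have been investigated one class of surfaces at a time. Rams \cite{rams} finds the code of a quartic with eight cusps, and Barth and Rams \cite{br} compute the codes of several families of cuspidal sextics. Nodal rational surfaces are treated in \cite{dmp}. Nodal K3 surfaces and nodal surfaces of low degree are treated in \cite{cc}, the K3 case by means of \cite{nik} and the Torelli theorem. Borisov, Rito and Roulleau \cite{brr} exclude a quintic with twenty cusps by showing that neither of two candidate codes occurs on it. The restriction common to all these settings is that $\overline R$ is an even lattice.

Here we solve the existence problem for arbitrary surfaces and arbitrary configurations of $A_n$, $D_n$ and $E_n$ points. For every $k=2,4,8,\ldots$ the $k$-torsion of $R^*/R$ carries an explicit trilinear form $\tau_k$ with values in $\FF_2$ (Sect.~\ref{codes}). We prove:

\begin{quote}
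{\em An overlattice $M\supset R$ of finite index occurs as $\overline R$ on a simply connected surface if and only if $M$ is even and all the forms $\tau_k$ vanish on $M/R$. The surface $Y$ can then be chosen with ample canonical class, and so that the fundamental group of its smooth part is dual to $M/R$.}
\end{quote}

\noindent
Theorem~\ref{main} gives the answer without any assumption on the fundamental group. The ternary Golay code turns out to be the code of a surface with twelve cusps, whereas the Niemeier lattice with root system $8A_3$ is excluded by $\tau_4$. Our construction gives no control of the Chern numbers, and it does not produce surfaces in $\PP^3$. In particular it yields no new bound for the number of cusps in a given degree.

The proof has two parts. In Sect.~\ref{cancel} we show that one realizable configuration of singularities can be {\em subtracted} from another. This reduces the problem to the computation of an abelian group. In Sect.~\ref{relations} we obtain enough relations in that group from explicit surfaces.

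Several ingredients are borrowed. We use variants of Kawamata's covering trick \cite{kaw}, of the Godeaux--Serre construction \cite{ser} and of linkage. The multiple planes of Lemma~\ref{planes} are modelled on the surfaces $s_1\cdots s_k=s^3$ of \cite{br}. In topology, cup products and binary codes are related in \cite{kp}, and fixed point data on $4$-manifolds are realized in \cite{ee}.

All varieties are complex. We write $Y^*$ for the smooth part of $Y$, and $G[k]$ for the $k$-torsion of an abelian group $G$.

\section{Codes and triple products}\label{codes}

Let $P=\CC^2/\Gamma$ be a rational double point with link $L$ and (negative definite) root lattice $R_P$. We put
$$A_P:=\Hom(\Gamma,\QQ/\ZZ)=H^1(L,\QQ/\ZZ)\cong H^2(L,\ZZ)=R_P^*/R_P .$$
This group is cyclic, except for $D_{2m}$, where it is $(\ZZ/2)^2$. It carries the forms
$$q(u):=-u^2\in\QQ/2\ZZ,\qquad b(u,v):=-u.v\in\QQ/\ZZ ,$$
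and $b$ is the linking form of $L$ up to sign. For $A_{n-1}$ we use the generator $\gamma=\mathrm{diag}(e^{2\pi i/n},e^{-2\pi i/n})$ of $\Gamma$. If $u(\gamma)=j/n$ and $v(\gamma)=j'/n$, then
\begin{equation}\label{forms}
q(u)=j(n-j)/n,\qquad b(u,v)=-jj'/n .
\end{equation}

Let $k\geq2$ be a power of two, so that $A_P[k]=H^1(L,\ZZ/k)$. A class $u$ in this group satisfies $u\cup u=\frac k2\beta u$, where $\beta$ is the Bockstein map. Since $A_P[k]$ has at most two generators, all triple products are multiples of $k/2$.

\begin{definition}
The symmetric trilinear form $\tau_k:A_P[k]^3\to\FF_2$ is given by
$$\langle u\cup v\cup w,[L]\rangle=\tfrac k2\,\tau_k(u,v,w)\in\ZZ/k .$$
\end{definition}

\noindent
It is determined by the identity
\begin{equation}\label{diag}
\tau_k(u,u,w)=k\,b(u,w)\pmod 2 .
\end{equation}
Thus, if $A_P$ is cyclic of order $n$, then $\tau_k(u,v,w)=1$ exactly when $n/k$ is an odd integer and $u,v,w$ all have order $k$. For $D_{2m}$ only $\tau_2$ can be non-zero.

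For points $P_1,\ldots,P_s$ we put $A:=\bigoplus A_{P_i}$ and define $q$, $b$, $\tau_k$ on $A$ by summing over the points.

\begin{lemma}\label{necessary}
Let $Y$ be a projective surface, possibly disconnected, whose singularities are the rational double points $P_1,\ldots,P_s$. Let $\rho:H^1(Y^*,\QQ/\ZZ)\to A$ be the restriction. Then $q(\rho u)=0$ for all $u$, and $\tau_k(\rho u,\rho v,\rho w)=0$ whenever $ku=kv=kw=0$.
\end{lemma}

\begin{proof}
The Bockstein image of $u$ is a torsion class in $H^2(Y^*,\ZZ)=H^2(\widetilde Y,\ZZ)/R$. Lift it to $D\in H^2(\widetilde Y,\ZZ)$. A multiple of $D$ lies in $R$, so $K_{\widetilde Y}.D=0$ and $D^2$ is even. This gives $q(\rho u)=0$.

If $u,v,w$ are killed by $k$, they come from $H^1(Y^*,\ZZ/k)$. Their product vanishes on the union of the links, which is a boundary in $Y^*$.
\end{proof}

\section{Cancellation of singularities}\label{cancel}

In this section $G$ is any finite group. A {\em $G$-surface} is a projective surface $Y$ with quotient singularities, possibly disconnected, together with an \'etale $G$-torsor over $Y^*$. We denote by $X$ the normalization of $Y$ in the torsor, so that $Y=X/G$.

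A singular point has the form $\CC^2/\Gamma$, where $\Gamma\subset\GL_2$ acts freely off the origin. Near it the torsor is given by a homomorphism $\varphi:\Gamma\to G$. The analytic isomorphism class of the germ with its torsor is called a {\em symbol} and is written $[\Gamma,\varphi]$. The {\em type} of $Y$ is the formal sum of the symbols of its singular points. A sum of symbols is {\em realizable} if it is the type of a $G$-surface. Disjoint unions show that realizable sums are closed under addition.

\begin{definition}
$\cA(G)$ is the free abelian group on all symbols, modulo the subgroup generated by the realizable sums.
\end{definition}

\noindent
Torsors can be pushed forward, so $\cA(G)$ is functorial in $G$. If $\varphi$ is trivial, then $[\Gamma,\varphi]$ is realizable: compactify $\CC^2/\Gamma$ and resolve the singularities at infinity.

In the next lemma $E=\CC^2$, and $\xi,\xi'$ are $E$-valued coordinates on $E\oplus E$.

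\begin{lemma}\label{threefold}
Let $a,a'$ be sums of symbols with non-negative coefficients. Let $Y$ and $Y'$ be $G$-surfaces of types $a+a'$ and $a'$. Then there exist a normal projective threefold $W$, possibly disconnected, a finite set $\Sigma$ outside which $W$ is smooth, a $G$-torsor on $W\setminus\Sigma$, and divisors $D,D'$ with the following properties.

The points of $\Sigma\cap(D\cup D')$ correspond bijectively to the singular points of $Y$. At the point corresponding to $[\Gamma,\varphi]$ we have
$$W=\{\xi\wedge\xi'=0\}/\Gamma,\qquad D=\{\xi'=0\}/\Gamma ,$$
and the torsor is given by $\varphi$. At the points of $a'$ we have $D'=\{\xi=0\}/\Gamma$, and $D'$ misses the points of $a$.
\end{lemma}

\begin{proof}
We discard the smooth components of $Y$ and $Y'$, and pair the singular points of $Y'$ with points of $Y$ having the same symbols.

\smallskip\noindent
{\em Step 1: an affine threefold.}
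Put $H:=\GL_2\times G$. Choose dense affine open sets $U\subset Y$ and $U'\subset Y'$ containing the singular points. The fibre product of the given torsor with the frame bundle of $U^*$ is an $H$-torsor. The spectrum $\Pi$ of its ring of functions is a smooth affine $H$-variety with $\Pi/H=U$. Indeed, over a neighbourhood of a singular point it is an open subset of $H\times^\Gamma E$, where $\Gamma$ is embedded by $\gamma\mapsto(\gamma,\varphi(\gamma))$.

Define $\Pi'$ in the same way, and glue $\Pi$ to $\Pi'$ along the orbits over the paired points. Embed the resulting affine $H$-variety $Q$ in an $H$-module $V$. After adding summands we may write
$$V=V'\oplus\mathfrak{gl}_2\oplus E\oplus E .$$

Let $x\in Q$ lie over a singular point, with stabilizer $\Gamma$. Its orbit is closed and has tangent space $\mathfrak{gl}_2$. Hence a linear slice at $x$ is the $\Gamma$-module $V'\oplus E\oplus E$. The variety $Q$ meets the slice in one or two smooth branches, whose tangent spaces are independent copies of $E$. So there are equivariant analytic coordinates $(w,\xi,\xi')$ on the slice in which
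$$\Pi=\{w=\xi'=0\}\quad\mbox{and, at a paired point,}\quad \Pi'=\{w=\xi=0\}.$$
Let $I$ be the ideal of $Q$ in the slice. The components of the equivariant map $(w,\xi\wedge\xi')$ lie in $I$. Since $H$ is reductive, equivariant jets along finitely many closed orbits can be prescribed. Thus there is an equivariant polynomial map
$$F=(F_1,F_2):V\to V'\oplus\Lambda^2E$$
which vanishes on $Q$ and agrees with $(w,\xi\wedge\xi')$ modulo $\mm^2I$ on each slice.

Take $F_1$ as the new coordinate $w$. On $\{w=0\}$ we then have $F_2=(\xi+\eta)\wedge\xi'$, where $\eta$ has entries in $\mm^2$, and in $\mm^2\cdot(\xi)$ at a paired point. By averaging, $\eta$ can be taken equivariant. Replacing $\xi$ by $\xi+\eta$ does not change the equations of the branches, and $F^{-1}(0)$ becomes $\{w=0,\ \xi\wedge\xi'=0\}$.

By Luna's slice theorem \cite{luna}, the quotient $F^{-1}(0)/\!/H$ has the required germs at the points of a finite set $\Sigma_0$. Choose an affine neighbourhood $W_0$ of $\Sigma_0$, each of whose components meets $\Sigma_0$, such that $W_0\setminus\Sigma_0$ is a smooth threefold over which $F^{-1}(0)$ is an $H$-torsor. Dividing by $\GL_2$ only, we get a finite $G$-cover $\widehat W_0\to W_0$ which is \'etale outside $\Sigma_0$.

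\smallskip\noindent
{\em Step 2: compactification.}
Let $Z$ be the projective $G$-variety obtained by gluing $X$ and $X'$ over the paired points. A dense open subset $Z_0\subset Z$ is a closed subvariety of $\widehat W_0$, and $G$ acts freely on $Z\setminus Z_0$. Embed $Z$ equivariantly in some $\PP^r$, so that an invariant linear form is non-zero at the points over $\Sigma_0$. After shrinking $W_0$, the set $Z_0$ lies in the corresponding affine chart, which is a $G$-module. The map $Z_0\to\PP^r$ therefore extends equivariantly to $\widehat W_0$.

Take a projective $G$-compactification of $\widehat W_0$, and let $\widehat W_1$ be the normalized closure of the graph of this extension. The points in the closure of $Z_0$ that do not lie in $Z_0$ are mapped to $Z\setminus Z_0$, so their stabilizers are trivial.

Put $W_1:=\widehat W_1/G$, and let $D_1,D_1'$ be the closures of $U\cap W_0$ and $U'\cap W_0$. We have shown that the cover is \'etale outside $\Sigma_0\cup\Delta$, where $\Delta$ is a closed set disjoint from $W_0\cup D_1\cup D_1'$. After blowing up outside $W_0$, we may assume that $W_1\setminus\Sigma_0$ is smooth and that $\Delta=\sum\Delta_j$ is a simple normal crossing divisor.

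\smallskip\noindent
{\em Step 3: removing the ramification along $\Delta$.}
Let $x\in\Delta_j$. Since $\Delta$ is disjoint from $D_1\cup D_1'$, a sufficiently ample line bundle has sections $s,s'$ with these properties: they agree on $D_1\cup D_1'$, they do not vanish on $\Sigma_0$, $s'(x)\neq0$, and $s$ is a local equation of $\Delta_j$ at $x$. Choose finitely many quotients $\phi_\alpha=s/s'$ of this kind which contain a local equation for every $\Delta_j$ at each of its points.

Let $W_2$ be the normalization of $W_1$ in the algebra obtained by adjoining the $|G|$-th roots of all the $\phi_\alpha$. By Abhyankar's lemma, the pulled-back torsor extends across the preimage of $\Delta$. The map $W_2\to W_1$ is \'etale over a neighbourhood of $\Sigma_0$. Setting all the roots equal to $1$ lifts $D_1\cup D_1'$ over this neighbourhood.

Let $\Sigma$ be the preimage of $\Sigma_0$, and let $W$ be a resolution of $W_2$ away from $\Sigma$. We take for $D,D'$ the closures of the lifts in $W$.
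\end{proof}

\begin{proposition}\label{cancellation}
A sum of symbols with non-negative coefficients is realizable if and only if it vanishes in $\cA(G)$.
\end{proposition}

\begin{proof}
If $a$ vanishes in $\cA(G)$, there is an $a'$ such that $a'$ and $a+a'$ are realizable. Apply Lemma~\ref{threefold}. On the cone $\xi\wedge\xi'=0$ the ratio $t=\xi/\xi'$ is a $\Gamma$-invariant function with divisor $\{\xi=0\}-\{\xi'=0\}$. Hence $\OO_W(D-D')$ is invertible except at the points of $a$.

Twist this sheaf by an ample line bundle so that it becomes globally generated. Let $S$ be the divisor of a general section. Away from the points of $a$, the surface $S$ is smooth and misses $\Sigma$.

At a point of $a$, the module $\OO(D)$ on the cone is minimally generated by $1$ and $t$. Our section is $\alpha+\beta t$, where $\alpha,\beta$ are invariant and $\alpha(0)\neq0$. Its divisor on the cone is $\{\alpha\xi'+\beta\xi=0\}$, which projects isomorphically and equivariantly onto the $\xi$-plane. So $S$ has the symbol $[\Gamma,\varphi]$ there, and its type is $a$.
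\end{proof}

We now adjust the fundamental group, using two standard facts.

\begin{itemize}
\item[(L)] If $U\subset\PP^N$ is smooth, connected, locally closed and of dimension three, then a general hyperplane section of $U$ is connected and has the same fundamental group \cite[II.1.2]{gm}.
\item[(D)] Let $f$ be a map germ which defines an isolated complete intersection singularity and is equivariant for a finite group. There is a $\nu$ such that $\{f=g\}$ is equivariantly isomorphic to $\{f=0\}$ for every equivariant $g$ with entries in $\mm^\nu$.
\end{itemize}
Fact (D) is finite determinacy \cite{wall}. The vector fields in its usual proof solve linear equations, so they can be averaged over the group.

\begin{proposition}\label{lefschetz}
Let $Y$ be a $G$-surface with only rational double points. Then there is a connected $G$-surface $Y_1$ of the same type such that $K_{Y_1}$ is ample and the torsor is the universal cover of $Y_1^*$.
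\end{proposition}

\begin{proof}
The surface $X$ has at worst rational double points. Let $\Sigma\subset X$ be the preimage of the singular set of $Y$. Embed $X$ equivariantly in $\PP^N$. After adding copies of the regular representation, the points of $\PP^N$ with non-trivial stabilizer form a set of codimension at least four.

Let $T$ be the intersection of $N-3$ general invariant forms which vanish on $X$ and whose degree is a large multiple of $|G|$. Outside $X$, the threefold $T$ is smooth and $G$ acts freely on it. Along $X\setminus\Sigma$ such forms generate the conormal bundle, of rank $N-2$. So $T$ has only finitely many singular points, and it is normal. Put $T^\circ:=T\setminus(\Sigma\cup\mathrm{Sing}\,T)$. A general hyperplane section of $T^\circ$ is a smooth complete intersection surface. By (L), $T^\circ$ is simply connected and $\pi_1(T^\circ/G)=G$.

For large $\nu$ consider the sheaf
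$$\mathcal M:=\OO_T+I_\Sigma^\nu\,\OO_T(X)\subset\OO_T(X).$$
If $m$ is a large multiple of $|G|$, the invariant sections of $\mathcal M(m)$ embed $T^\circ/G$. Take such a section of the form $s_0+\lambda s_1$. Here $s_0$ is an invariant form without zeros on $T\setminus T^\circ$, the section $s_1$ is general, and $\lambda$ is small and general. Let $S$ be its divisor as a section of $\OO_T(X)(m)$. By Bertini's theorem and (L), the surface $(S\cap T^\circ)/G$ is smooth and connected, with fundamental group $G$.

Let $x\in T\setminus T^\circ$. Near $x$, the surface $X$ is defined in $\PP^N$ by a map $f$ with $N-2$ components, equivariant for the stabilizer of $x$. Up to a unit our section is $1-\theta$, with $\theta\in\OO_T(X)$ invariant. The ideal of $S$ in $T$ is generated by the components of $f-\theta f$. Lift the regular map $\theta f$ to an equivariant map $g$ on $\PP^N$. Then $S\subset\{f=g\}$.

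If $x\notin\Sigma$, then $df$ has maximal rank and $g$ is small, so $S$ is smooth at $x$ or misses it. If $x\in\Sigma$, we can take $g$ with entries in $\mm^\nu$. Then $x\in S$, and by (D) the germ $\{f=g\}$ is equivariantly isomorphic to $(X,x)$. This germ is reduced and irreducible, so it equals $(S,x)$. Thus $Y_1:=S/G$ has the required type and fundamental group.

Finally, $\omega_S$ is a quotient of $\omega_T(X)(m)$. For large $m$ it follows that $\omega_S(-1)$ is globally generated. Hence $K_S$ and $K_{Y_1}$ are ample.
\end{proof}

\section{Relations between singularities}\label{relations}

From now on $G$ is abelian and written additively. For $g\in G[n]$, let $f_n(g)\in\cA(G)$ be the class of an $A_{n-1}$ point with $\varphi(\gamma)=g$. We have $f_n(0)=0$ and $f_n(-g)=f_n(g)$, and we set $f_1:=0$. Put
\begin{align*}
B_n(g,h)&:=f_n(g+h)-f_n(g)-f_n(h),\\
T_n(g,h,l)&:=B_n(g+h,l)-B_n(g,l)-B_n(h,l).
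\end{align*}
Both expressions are symmetric in their arguments.

Fix $N$. Call $\mu=(m,c)\in\ZZ/N\oplus G$ {\em admissible} if $\langle\mu\rangle\cap G=0$. Two admissible elements $\mu,\mu'$ define a torsor on $\{xy\neq0\}\subset\CC^2$ with these monodromies around the two axes. The normalized $\ZZ/N$-cover $t^N=x^my^{m'}$ has cyclic quotient singularities over the origin. By admissibility it carries a $G$-torsor on its smooth part. Let $\mu*\mu'\in\cA(G)$ be the sum of the resulting symbols. Note that $\mu*\mu=0$, because the monodromy is then trivial.

If $\mu=(1,c)$ and $\mu'=(m,c')$, there is one point over the origin. Its local group is generated by the loop with winding numbers $(m,-1)$, whose monodromy is $mc-c'$. For $m$ prime to $N$ the point has type $\frac1N(m,-1)$, and every cyclic quotient singularity of order $N$ arises in this way. For $N=mn$ we get
\begin{equation}\label{local}
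(1,c)*(m,c')=f_n(mc-c'),\qquad (m,c)*(m,c')=m\,f_n(c-c').
\end{equation}

Below, $\{\mu\}$ denotes the generator corresponding to $\mu$ in the free abelian group on the admissible elements. A formal sum $a=\sum a_i\{\mu_i\}$ is {\em balanced} if $\sum a_i\mu_i=0$.

\begin{lemma}\label{planes}
If $a=\sum a_i\{\mu_i\}$ and $a'=\sum a_i'\{\mu_i\}$ are balanced, then
$$Q(a):=\sum_{i<j}a_ia_j\;\mu_i*\mu_j=0\qquad\mbox{and}\qquad\sum_{i,j}a_ia_j'\;\mu_i*\mu_j=0 .$$
\end{lemma}

\begin{proof}
Suppose first that all $a_i$ are positive. Take general plane curves $C_i$ of degrees $a_i$. Since $a$ is balanced, the complement of $\bigcup C_i$ has a $(\ZZ/N\oplus G)$-torsor with monodromy $\mu_i$ around $C_i$. The normalized $\ZZ/N$-cover of $\PP^2$ is a $G$-surface of type $Q(a)$.

The second expression is the polarization of $Q$, so it vanishes for positive balanced $a,a'$. Every balanced sum is a difference of positive ones, and the lemma follows.
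\end{proof}

\begin{lemma}\label{rules}
Let $g,h\in G[n]$ and $m\in\ZZ$.
\begin{itemize}
\item[\rm(a)] $T_n$ is trilinear, $2T_n=0$ and $T_n(g,g,h)=0$.
\item[\rm(b)] $f_n(mg)=m^2f_n(g)$ and $B_n(mg,h)=mB_n(g,h)$. The order of $f_n(g)$ divides $n$ if $n$ is odd, and $2n$ if $n$ is even.
\item[\rm(c)] $f_{mn}(g)=mf_n(g)$ for $m\geq1$.
\item[\rm(d)] Let $\Gamma\subset\GL_2$ be cyclic of order $n$, and let $\varphi,\varphi'$ take values in $\langle g\rangle$ and $\langle h\rangle$ respectively. Then $[\Gamma,\varphi+\varphi']-[\Gamma,\varphi]-[\Gamma,\varphi']$ is a multiple of $B_n(g,h)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $N=n$. Drop the index $n$, and abbreviate $\{(1,c)\}$ to $\{c\}$. Lemma~\ref{planes} for $\{g+h\}-\{g\}-\{h\}+\{0\}$ gives the parallelogram law
\begin{equation}\label{parallel}
f(g+h)+f(g-h)=2f(g)+2f(h).
\end{equation}
It implies $f(mg)=m^2f(g)$ and $T(g,g,h)=0$. It also implies $T(g,h,-l)=-T(g,h,l)$. Changing all three signs leaves $T$ unchanged, so $2T=0$.

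Let $s=g_1+\ldots+g_4$, and let $S_r$ be the sum of the values of $f$ on all sums of $r$ of the $g_i$. Apply Lemma~\ref{planes} to $\sum\{g_i\}-\{s\}-3\{0\}$. By (\ref{parallel}) we have $\sum_{i<j}f(g_i-g_j)=6S_1-S_2$, so the result is
$$3f(s)-S_3-S_2+3S_1=0 .$$
From $2T=0$ we get $2f(s)-2S_2+4S_1=0$. Subtraction yields $f(s)-S_3+S_2-S_1=0$, which says that $T$ is trilinear. This proves (a).

Now $T(mg,g,h)=0$, so $B(mg,h)=mB(g,h)$. Moreover, $n^2f(g)=f(ng)=0$ and $2nf(g)=B(ng,g)=0$. This proves (b).

For (c), take $N=mn$ and $a=\{(1,g)\}-\{(1,0)\}+\{(m,0)\}-\{(m,g)\}$. By (\ref{local}),
$$f_{mn}(g)=f_n(mg)-f_n((m-1)g)+f_n(g)-mf_n(g)=mf_n(g).$$

For (d), take $N=n$. The symbols on $\CC^2/\Gamma$ are the elements $F(c):=(1,c)*(m,0)$, for a suitable $m$ prime to $n$. Pairing $\{c+c'\}-\{c\}-\{c'\}+\{0\}$ with $\{(m,0)\}-m\{(1,0)\}$ gives
$$F(c+c')-F(c)-F(c')=mB_n(c,c').$$
We apply this with $c\in\langle g\rangle$ and $c'\in\langle h\rangle$, and use (b).
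\end{proof}

\begin{lemma}\label{de}
In $\cA(G)$, every symbol of type $D$ or $E$ is an integral combination of elements $f_n(g)$.
\end{lemma}

\begin{proof}
For $E_8$ the map $\varphi$ is trivial. In the other cases, by functoriality, we may assume that $\varphi$ is the abelianization of $\Gamma$. Consider the following Weierstrass surfaces over $\PP^1$. Here $m\geq0$, and $a,c$ are general polynomials in $t$ of suitable degrees.
$$
\begin{array}{l|l|l}
\mbox{point over }t=0&\mbox{equation}&\mbox{torsion sections}\\ \hline
D_{2m+4}&y^2=x(x-ta)(x-t^{m+1}c)&(\ZZ/2)^2\\
D_{2m+5}&y^2+t^{m+1}a(x+tc)y=x^2(x+tc)&\ZZ/4\\
E_6&y^2+taxy+t^2cy=x^3&\ZZ/3\\
E_7&y^2=x(x^2+t^2ax+t^3c)&\ZZ/2
\end{array}
$$
All other singular fibres are multiplicative, so all other singular points are of type $A$.

Let $O$ be the zero section and $F$ a fibre. For a torsion section $\sigma$, the Weil divisor class $\sigma-O-((\sigma-O).O)F$ is torsion, since all fibres are irreducible. It depends additively on $\sigma$. We obtain a homomorphism from the listed group to $H^1(Y^*,\QQ/\ZZ)$.

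Torsion sections inject into the component group of an additive fibre. Comparing orders, we see that the listed group restricts isomorphically onto $A_P$, where $P$ is the point over $t=0$. So there is a torsor for which $P$ has the given symbol.
\end{proof}

Let $\cS(G)\subset\cA(G)$ be the subgroup generated by the symbols of rational double points. It is generated by the $f_n(g)$, so it is a torsion group. For a sum $z=\sum z_i[\Gamma_i,\varphi_i]$ of such symbols and a character $u:G\to\QQ/\ZZ$, put $q_z(u):=\sum z_i\,q(u\circ\varphi_i)$. Define $b_z(u,v)$ in the same way, and also $\tau_{k,z}(u,v,w)$ for characters killed by $k$.

\begin{lemma}\label{descend}
The forms $q_z$, $b_z$, $\tau_{k,z}$ depend only on the class of $z$ in $\cS(G)$.
\end{lemma}

\begin{proof}
Let $z=a-a'$ vanish in $\cA(G)$, where $a,a'$ have non-negative coefficients. Choose $m>0$ with $ma'=0$ in $\cA(G)$. By Proposition~\ref{cancellation}, both $ma'$ and $a+(m-1)a'$ are realizable. Their forms vanish by Lemma~\ref{necessary}, and $z$ is their difference.
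\end{proof}

It remains to compare singularities whose local monodromy groups have different orders.

\begin{lemma}\label{projection}
Let $k>1$ be a power of a prime $p$, and put $n=pk$. Then
$$B_k(pg,h)=B_n(g,h)\qquad\mbox{for all } g\in G[n],\ h\in G[k].$$
\end{lemma}

\begin{proof}
By functoriality we may assume that $G=\ZZ/n\oplus\ZZ/k$, with generators $g$ and $h$.

Let the group $\mu_n$ of $n$-th roots of unity act on $\PP^2$ by $(x:y:z)\mapsto(\zeta^kx:\zeta y:z)$. The action is free outside the line $\ell=\{y=0\}$ and the point $(0:1:0)$. Blow up the $p$ points of $\ell$ with $x^p=z^p$. Contract the strict transform of $\ell$, whose square is $1-p$, and divide by $\mu_n$. The resulting surface $Y_0$ has a $\ZZ/n$-torsor on $Y_0^*$ and three singular points:
\begin{itemize}
\item A point $P_0$ of type $A_{k-1}$ comes from the exceptional curves. In the chart $z=1$ it is the image of the origin of the coordinates $y$, $(x-1)/y$.
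\item The image $P_1$ of $(0:1:0)$ is a cyclic quotient point of order $n$.
\item The image $P_2$ of $\ell$ has a local group which extends $\mu_n$ by the scalars $\mu_{p-1}$. This group is abelian and acts freely off the origin, so it is cyclic of order $n(p-1)$.
\end{itemize}

Consider the $n$ lines $\zeta y-\zeta^kx+z=0$, where $\zeta\in\mu_n$. They miss $(0:1:0)$. They meet $\ell$ only at the blown-up points, and $k$ distinct lines pass through each of those points. No three of them meet elsewhere. Indeed, if $xyz\neq0$, the equation $|\zeta y+z|=|x|$ has at most two solutions on the unit circle. If $y\neq0$ and $xz=0$, at most one $\zeta\in\mu_n$ is possible. So the lines map onto a nodal rational curve $C\subset Y_0^*$.

The invariant function
$$\phi:=z^{-n}\prod_{\zeta\in\mu_n}(\zeta y-\zeta^kx+z)$$
has divisor congruent to $C$ modulo $k$. Thus $\phi^{1/k}$ defines a $\ZZ/k$-torsor on $Y_0^*\setminus C$. In the above coordinates, $\phi$ is $y^k$ times an invariant unit. Hence, for a suitable choice of generators, the combined $G$-torsor has the symbol $f_k(pg+h)$ at $P_0$.

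We now remove the branch curve. Blow up the nodes of $C$, and enough smooth points of $C$ to make its square negative. Whenever $C$ meets an exceptional curve along which $\phi$ has order $j<k$, blow up the intersection point. The new curve has order $j+1$. In the end the exceptional curves of order less than $k$ form disjoint chains which miss $C$. Contract these chains and the smooth rational curve $C$. This creates cyclic quotient singularities, so the surface remains projective \cite{art}. The contracted curves have simply connected neighbourhoods, on which the $\ZZ/n$-torsor is trivial. So the monodromy at the new points lies in $\langle h\rangle$.

We have constructed a $G$-surface. Let $\pi_1,\pi_2:G\to G$ be the projections onto $\langle g\rangle$ and $\langle h\rangle$, and apply $1-\pi_{1*}-\pi_{2*}$ to its type. The new points contribute zero, and $P_0$ contributes $B_k(pg,h)$. By Lemma~\ref{rules}(c),(d), the points $P_1,P_2$ contribute multiples of $B_n(g,h)$. Therefore $B_k(pg,h)=mB_n(g,h)$ for some integer $m$.

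Let $u,v$ be the characters dual to $g,h$. By (\ref{forms}), we have $b_z(u,v)=-1/k$ both for $z=B_k(pg,h)$ and for $z=B_n(g,h)$. Lemma~\ref{descend} gives $m\equiv1\pmod k$. Since $kB_n(g,h)=B_n(g,kh)=0$, the lemma follows.
\end{proof}

\begin{lemma}\label{levels}
Let $k>1$ be a power of a prime $p$, put $n=pk$, and let $g\in G[n]$.
\begin{itemize}
\item[\rm(a)] $f_k(pg)$ is a multiple of $f_n(g)$.
\item[\rm(b)] Let $p=2$ and $h\in G[k]$. Then $T_k(2g,h,l)=0$ for all $l\in G[k]$, and $T_n(g,h,l)=0$ for all $l\in G[n]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Lemma~\ref{projection} with $h=pg$ gives $2f_k(pg)=2pf_n(g)$. This suffices for odd $p$, because both elements then have odd order.

For $p=2$, let $\zeta=e^{2\pi i/n}$. The automorphism $\sigma=\mathrm{diag}(\zeta,\zeta^{-1},1,-1)$ acts on the smooth surface
$$x^k+y^k+zw(z^{k-2}+w^{k-2})=0 .$$
Every non-trivial stabilizer contains $\sigma^k$, which fixes only the lines $x=y=0$ and $z=w=0$.

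The first line meets the surface in $k$ points. Two of them are fixed by $\sigma$, with tangent eigenvalues $\zeta^{\pm1}$ and $-\zeta^{\pm1}$. The others form $k/2-1$ orbits with stabilizer $\langle\sigma^2\rangle$. The second line meets the surface in one orbit, with stabilizer $\langle\sigma^k\rangle$. The quotient surface gives the relation
$$f_n(g)+f_n((k+1)g)+(k/2-1)f_k(2g)+f_2(kg)=0 .$$

For $k=2$ this reads $f_2(2g)=-2f_4(g)$. For $k\geq4$ it follows, by induction on $k$, that $f_2(kg)=-2f_4(\frac k2g)$ is an even multiple of $f_k(2g)$. Since $k/2-1$ is odd, an odd multiple of $f_k(2g)$ is a multiple of $f_n(g)$. The order of $f_k(2g)$ is a power of two, so (a) follows.

(b) Polarizing Lemma~\ref{projection} in each variable gives
\begin{align*}
T_n(g,h,l)&=T_k(2g,h,2l)&&\mbox{for } l\in G[n],\\
T_n(g,h,l)&=T_k(2g,h,l)&&\mbox{for } l\in G[k].
\end{align*}
For $l\in G[k]$ we obtain $T_k(2g,h,l)=2T_k(2g,h,l)=0$. The first identity now gives the second assertion.
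\end{proof}

\section{Surfaces with a given code}

\begin{thm}\label{main}
Let $P_1,\ldots,P_s$ be rational double points, let $K$ be a finite abelian group, and let $\rho:K\to A=\bigoplus A_{P_i}$ be a homomorphism. The following are equivalent.
\begin{itemize}
\item[\rm(i)] There is a projective surface $Y$, singular exactly at points of the types $P_1,\ldots,P_s$, such that $\rho$ lifts to a homomorphism $K\to H^1(Y^*,\QQ/\ZZ)$.
\item[\rm(ii)] We have $q(\rho u)=0$ for all $u\in K$, and $\tau_k(\rho u,\rho v,\rho w)=0$ for all $k=2,4,8,\ldots$ and all $u,v,w\in K[k]$.
\item[\rm(iii)] There is a connected surface as in {\rm(i)} such that $K_Y$ is ample, $\pi_1(Y^*)=\Hom(K,\QQ/\ZZ)$, and $\rho$ is the restriction map.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (iii) implies (i), and (i) implies (ii) by Lemma~\ref{necessary}. Assume (ii). Put $G:=\Hom(K,\QQ/\ZZ)$, let $\varphi_i:\Gamma_i\to G$ be dual to the components of $\rho$, and set $z:=\sum[\Gamma_i,\varphi_i]$. The forms $q_z$, $b_z$, $\tau_{k,z}$ vanish. By Propositions~\ref{cancellation} and~\ref{lefschetz}, it is enough to show that $z=0$ in $\cS(G)$.

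Write $G=\bigoplus\langle e_i\rangle$, where the orders $n_1\geq n_2\geq\ldots$ of the $e_i$ are prime powers. We claim that $\cS(G)$ is generated by the following elements:
$$
\begin{array}{ll}
\alpha_i:=f_{n_i}(e_i),&\\
\beta_{ij}:=B_{n_i}(e_i,e_j)&\mbox{for } i<j \mbox{ with } n_j\mid n_i,\\
\theta_{ijl}:=T_{n_i}(e_i,e_j,e_l)&\mbox{for } i<j<l \mbox{ with } n_i=n_j=n_l \mbox{ even}.
\end{array}
$$

By Lemma~\ref{de}, the $f_n(g)$ generate $\cS(G)$. By Lemma~\ref{rules}(b), $B_n$ vanishes on elements of coprime orders. In view of Lemma~\ref{rules}(c), we need only consider $f_k(g)$ with $k$ a power of a prime $p$.

The group $G[k]$ is generated by the elements $e_{i,k}:=\max(1,n_i/k)\,e_i$ with $p\mid n_i$. By Lemma~\ref{rules}(a),(b), $f_k(g)$ is a combination of
$$f_k(e_{i,k}),\qquad B_k(e_{i,k},e_{j,k}),\qquad T_k(e_{i,k},e_{j,k},e_{l,k})\qquad(i<j<l).$$

If $k\geq n_i$, the first two are multiples of $\alpha_i$ and $\beta_{ij}$ by Lemma~\ref{rules}(c). If $k<n_i$, then $e_{i,k}=p\,e_{i,pk}$, and $e_{j,k}$ is a multiple of $e_{j,pk}$. By Lemmas~\ref{projection} and~\ref{levels}(a), the first two are then multiples of the corresponding elements for $pk$, and we repeat the argument.

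The third element vanishes for odd $p$, since it is killed by $2$ and by $k$. For $p=2$ it vanishes by Lemma~\ref{levels}(b) as soon as one of $n_i,n_j,n_l$ is larger or smaller than $k$. This proves the claim.

So we can write
$$z=\sum x_i\alpha_i+\sum x_{ij}\beta_{ij}+\sum x_{ijl}\theta_{ijl}.$$
By Lemma~\ref{descend}, the forms of the right-hand side vanish. Let $u_i$ be the character with $u_i(e_j)=\delta_{ij}/n_i$. When we evaluate a form on some of the $u_i$, generators involving any other index contribute zero. Formula (\ref{forms}) gives
$$0=q_z(u_i)=x_i(n_i-1)/n_i\in\QQ/2\ZZ .$$
Hence $x_i$ is divisible by $n_i$ if $n_i$ is odd, and by $2n_i$ if $n_i$ is even. By Lemma~\ref{rules}(b) we get $x_i\alpha_i=0$.

Next, $0=b_z(u_i,u_j)=-x_{ij}/n_j$ in $\QQ/\ZZ$. Since $n_j\beta_{ij}=0$, we get $x_{ij}\beta_{ij}=0$.

Finally, $0=\tau_{n_i,z}(u_i,u_j,u_l)=x_{ijl}$ in $\FF_2$, because only the term $f_{n_i}(e_i+e_j+e_l)$ of $\theta_{ijl}$ contributes. Since $2\theta_{ijl}=0$, we conclude that $z=0$.
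\end{proof}

\begin{cor}\label{lattices}
Let $R$ be a root lattice of type ADE, and let $M\supset R$ be an integral overlattice of finite index.
\begin{itemize}
\item[\rm(a)] The pair $(R,M)$ occurs as $(R,\overline R)$ with $\widetilde Y$ simply connected if and only if $M$ is even and every $\tau_k$ vanishes on $(M/R)[k]$.
\item[\rm(b)] It occurs on some surface, with the closure taken in $H^2(\widetilde Y,\ZZ)$ modulo torsion, if and only if $M$ is even.
\end{itemize}
In both cases $Y$ can be taken to be the canonical model of a surface of general type.
\end{cor}

\begin{proof}
The group $\overline R/R$ is the image of $H^1(Y^*,\QQ/\ZZ)$ in $A$. The group $\pi_1(\widetilde Y)$ is the quotient of $\pi_1(Y^*)$ by the normal subgroup generated by the local groups.

If $\widetilde Y$ is simply connected, the restriction to $A$ is therefore injective. Conversely, the surface in Theorem~\ref{main}(iii) has simply connected resolution if $\rho$ is injective. So (a) is the theorem for $K=M/R$.

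In (b), evenness is necessary by Lemma~\ref{necessary}. For the converse, put $e:=|A|$ and choose a surjection $\rho:(\ZZ/e^2)^r\to M/R$. If $k\mid e$, then $\rho$ kills the $k$-torsion. If $k\nmid e$, then $\tau_k=0$. Thus condition (ii) holds.
\end{proof}

By (\ref{diag}), the conditions on $\tau_k$ in (a) follow from evenness whenever the $2$-part of $M/R$ has at most two generators. For cusps they are vacuous, and $q$ is two thirds of the weight. We obtain:

\begin{cor}\label{cusps}
A ternary code $C\subset\FF_3^s$ is the code of a surface with exactly $s$ cusps, no other singularities and simply connected resolution if and only if all its weights are divisible by three, that is, if and only if $C$ is self-orthogonal.
\end{cor}

\section{Examples}

We refer to \cite{cs} for the codes and lattices below.

\begin{example}
The extended ternary Golay code is a self-dual $[12,6,6]$-code. By Corollary~\ref{cusps}, there is a surface of general type with twelve cusps whose three-divisible sets are the supports of the Golay words. The universal cover of its smooth part has group $(\ZZ/3)^6$.

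The two $[20,5,12]$-codes excluded for quintics in \cite{brr} have weights $12$, $15$ and $18$. Both therefore occur on other surfaces with twenty cusps.
\end{example}

\begin{example}
Consider the inclusions
$$7A_1\subset E_7,\qquad 8A_1\subset E_8,\qquad D_4+4A_1\subset E_8 .$$
The first two codes are the simplex code and the extended Hamming code. Each contains three words with exactly one common position. The third code is generated by $(0;1111)$, $(x;1100)$ and $(y;1010)$, where $x,y$ generate the discriminant group of $D_4$.

In all three cases $\tau_2\neq0$. These are the three subsystems of $E_8$ that are missing from Du Val's list of singularities of del Pezzo surfaces \cite{dv}. By Corollary~\ref{lattices}, these inclusions occur on no simply connected surface at all, but they do occur on surfaces with torsion.
\end{example}

\begin{example}
The Niemeier lattice with root system $3A_8$ has glue group $\ZZ/9\oplus\ZZ/3$. This group has odd order, so the lattice occurs on a simply connected surface.

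For the Niemeier lattice with root system $8A_3$, the glue group is a free $\ZZ/4$-module of rank four. Its reduction modulo two is the extended Hamming code. The form $\tau_2$ vanishes identically on points $A_3$. However, there are three words that are simultaneously odd in exactly one position, so $\tau_4\neq0$. Hence this lattice occurs on no simply connected surface.
\end{example}

\begin{remark}
The results of Sect.~\ref{cancel} hold for all finite groups, and they also give non-abelian examples. Let $G$ have an abelian Sylow $3$-subgroup $G_3$, and let $g_1,\ldots,g_s\in G$ have order three. Each $g_i$ defines a class $\lambda_i\in H_3(G,\ZZ)$, the image of the fundamental class of the link of a cusp. Then there is a surface with exactly $s$ cusps, $\pi_1(Y^*)=G$ and local generators conjugate to the $g_i$ if and only if $\sum\lambda_i=0$.

The condition is necessary because the union of the links is a boundary. Conversely, let $z'$ be the sum of the cusp symbols with monodromies $x^{-1}g_ix\in G_3$, taken over all $i$ and all cosets $xG_3$ fixed by $g_i$. Its class in $H_3(G_3,\ZZ)$ is the transfer of $\sum\lambda_i$, so it vanishes. Hence $b_{z'}=0$, which for cusps is equivalent to $q_{z'}=0$. By Theorem~\ref{main}, $z'$ is realizable.

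Let $z$ be the required type. The symbol of a cusp has order dividing three, and the number of cosets fixed by $g_i$ is congruent to $[G:G_3]$ modulo three. So the image of $z'$ in $\cA(G)$ is $\pm z$. Thus $z=0$, and Propositions~\ref{cancellation} and~\ref{lefschetz} apply. We do not know whether the assumption on $G_3$ can be dropped.
\end{remark}

\end{document}
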